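\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsmath}

\makeatletter \@addtoreset{equation}{section} \makeatother

\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newenvironment{Proof}{\noindent\emph{Proof\ }}{\hfill$\square$\\}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\osc{osc}

\title{\textbf{Lagrangian phases, Hessian measures and gradient potentials}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract} \noindent
We bound the gradient of any $k$-convex function, pointwise, by a Wolff
potential of its $k$-Hessian measure. This is the gradient counterpart of
Labutin's estimate, and the form of the potential is optimal. In particular,
for $k<n$, $k$-convex solutions of $\sigma_k(D^2u)=f$ are locally Lipschitz if
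$f$ lies in the Lorentz space $L^{n/k,1/k}$, and neither exponent can be
improved. The method resembles the argument of Thomas and Yau that plays the index
of a Lagrangian intersection against the phase. It also gives an interior
Lipschitz estimate for all the truncated Laplacians.
\end{abstract}

\section{Introduction}

Fix integers $1\le k\le n$, and let $\sigma_k(X)$ be the $k$th elementary
symmetric function of the eigenvalues of a symmetric $n\times n$ matrix $X$.
The operator $\sigma_k(D^2u)$ is elliptic on \emph{$k$-convex} functions, those
whose Hessian lies in the closure of
$$
\Gamma_k=\{X:\ \sigma_1(X)>0,\ldots,\sigma_k(X)>0\}.
$$
Trudinger and Wang \cite{TW1} extended it to all such functions, smooth or not,
as a measure $\mu=\mu_k[u]$. Labutin \cite{La} then showed that $u$ is
controlled pointwise by a nonlinear potential of $\mu$, as Kilpel\"ainen and
Mal\'y \cite{KM} had done for the $p$-Laplacian. Writing
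\begin{equation} \label{E}
E(x,r)=\left(\frac{\mu(B_r(x))}{r^{n-k}}\right)^{1/k},
\end{equation}
his potential is $\int_0^RE(x,r)\,dr$.

Scaling suggests that $Du$ should be controlled by the same integral taken
against $dr/r$. Gradient bounds of this kind were found for quasilinear
equations by Mingione \cite{Mi} and Duzaar--Mingione \cite{DM}, and refined by
Kuusi--Mingione \cite{KuM1}, \cite{KuM2}. Uniformly elliptic fully nonlinear
equations are treated in \cite{DKM}. For $1<k<n$ the Hessian case has, as far
as we know, remained open. The interior gradient estimates of Trudinger
\cite{Tr} and Chou--Wang \cite{CW} differentiate the equation $\sigma_k=f$, and
ask that $f^{1/k}$ be Lipschitz. For bounded $f$, \cite{Tr} gives H\"older
continuity with every exponent below one. Here we prove (Theorem \ref{main})
that for every $k$-convex $u$ and almost every $x$,
\begin{equation} \label{goal}
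|Du(x)|\ \le\ C\int_0^R\left(\frac{\mu(B_r(x))}{r^{n-k}}\right)^{1/k}
\frac{dr}r\ +\ \frac C{R^{n+1}}\int_{B_R(x)}|u|.
\end{equation}
The integral is the Wolff potential $\mathbf W^\mu_{k/(k+1),\,k+1}(x,R)$. We
deduce the sharp Lorentz condition on $f$ for $u$ to be Lipschitz, and $L^p$
gradient bounds (Corollary \ref{cor}). An example in Section \ref{eg} shows
that the potential cannot be weakened.

The difficulty is as follows. The proofs of the gradient bounds just cited for
other equations rest on the H\"older continuity of the gradient for the
homogeneous problem. For $k\ge2$ this is false here, since $\mu_k[\,|x_1|\,]=0$.
Homogeneous solutions are Lipschitz, but the known estimate costs a constant
factor each time it is used, so iterating it gives only H\"older bounds. What
we need is an estimate in which the Lipschitz constant is carried from one
scale to the next with factor \emph{exactly one}, and with an error linear in
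the perturbation. This is Theorem \ref{lip}.

Its proof resembles the uniqueness argument of Thomas and Yau \cite{TY}. They
intersect a special Lagrangian with a hamiltonian deformation of itself, find
an intersection point of extreme index, and exclude it by a formula relating
the index to the phases. Our proof can be read similarly for the Lagrangian graph of $Du$, with
a phase adapted to $\Gamma_k$. The two
Hessians at the extreme point have different indices, and there is a gap
between their phases (Lemma \ref{jump}, suggested by that formula). We use no
Floer cohomology. The point is found by maximising an action, using the
doubling of variables of Ishii and Lions \cite{IL}. A two-point function was
recently used for the three dimensional special Lagrangian equation by Li and
Wei \cite{LW}. The passage between scales by Poisson modification follows
\cite{La}, \cite{TW2}.

We write $B_r(x)$ for an open ball, dropping the centre when it is clear, and
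$\Lip(v;S)$ for the Lipschitz constant of $v$ on $S$. Symmetric matrices are
identified with quadratic forms, $X(\xi)=\langle X\xi,\xi\rangle$. Constants
$C$ depend only on $n$ and $k$. All our estimates are interior ones.

\section{Hessian measures} \label{hm}

We begin with the published facts that will be used.

The set $\Gamma_k$ is an open convex $O(n)$-invariant cone containing the
positive definite matrices, and $\sigma_k$ vanishes on its boundary. The matrix
$T=\partial\sigma_k/\partial X$ is positive definite on $\Gamma_k$, and
$\sigma_k(X+Y)\ge\sigma_k(X)$ for $X,Y\in\overline\Gamma_k$ (see \cite{CNS}).
For any smooth $u$, the matrix field $T(D^2u)$ is divergence free.

An upper semicontinuous $u:\Omega\to[-\infty,\infty)$ on a domain, not
identically $-\infty$, is \emph{$k$-convex} if every $C^2$ function touching it
from above has Hessian in $\overline\Gamma_k$ at the point of contact. A
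continuous $k$-convex function is \emph{maximal} if, in addition, no $C^2$
function touching it from below has Hessian in $\Gamma_k$ at the point of
contact.

\begin{itemize}
\item[(a)] \cite{TW1} $k$-convex functions are subharmonic. Their sums,
mollifications and locally uniform limits are $k$-convex. Each has a Radon
measure $\mu_k[u]$, equal to $\sigma_k(D^2u)\,dx$ if $u$ is $C^2$. If
$k$-convex $u_j$ converge to a $k$-convex $u$ in $L^1_{\rm loc}$, then
$\mu_k[u_j]\to\mu_k[u]$ weakly.
\item[(b)] \cite{CNS} If $B$ is a ball and $f\in C^\infty(\overline B)$ is
positive, there is a $k$-convex $w\in C^\infty(\overline B)$ with
$\sigma_k(D^2w)=f$ and $w|_{\partial B}=0$.
\item[(c)] \cite{HL} If $B$ is a ball and $g$ is continuous on $\partial B$,
there is a unique $g^B\in C(\overline B)$ that is maximal in $B$ and equals $g$
on $\partial B$. Any function in $C(\overline B)$ that is $k$-convex in $B$ and
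at most $g$ on $\partial B$ is at most $g^B$.
\end{itemize}

The next lemma says that $u$ is close to $u^B$ in the mean. Estimates of this
type are standard in the subject \cite{Tr}, \cite{La}; we include a proof of
the form we need.

\begin{Lemma} \label{mass}
Let $u$ be smooth and $k$-convex near the closure of $B=B_r$, and let
$\delta>0$. There is a $k$-convex $w\in C^\infty(\overline B)$, with $w\le0$,
such that $u^B+w\le u\le u^B$ and
$$
r^{-n}\int_{B_{r/4}}|w|\ \le\ Cr^{2-n/k}\big(\mu_k[u](B)+\delta|B|\big)^{1/k}.
$$
\end{Lemma}

\begin{Proof}
Take $w$ from (b), with $f=\sigma_k(D^2u)+\delta$. It is subharmonic, so
$w\le0$. By (c), $u\le u^B$. The function $u^B+w-u$ vanishes on $\partial B$.
At a positive maximum, $u-w$ plus a constant would touch $u^B$ from above. Then
$D^2u-D^2w\in\overline\Gamma_k$ there, giving
$\sigma_k(D^2u)\ge\sigma_k(D^2w)$, which is false. So $u^B+w\le u$.

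Centre $B$ at the origin, and let $-m=w(p)$ be the maximum of $w$ on
$\overline B_{r/4}$. Since $w\le0$ is subharmonic,
$$
\int_{B_{r/4}}|w|\le\int_{B_{r/2}(p)}|w|\le m\,|B_{r/2}|,
$$
so it remains to bound $m$, which we may assume positive. Set
$q=\frac m2(|x|^2/r^2-1)$. Then $w-q$ vanishes on $\partial B$ and is at most
$-m/2$ on $B_{r/4}$. Pick a regular value $-\tau\in(-m/2,0)$ of $w-q$. The set
$D=\{w-q<-\tau\}$ has smooth boundary, and $B_{r/4}\subset D\Subset B$.

The functions $q_t=q+t(w-q)$, $t\in[0,1]$, are $k$-convex. With $\nu$ the outer
normal, the divergence theorem gives
$$
\frac d{dt}\int_D\sigma_k(D^2q_t)=
\int_{\partial D}\langle T(D^2q_t)\nu,\nu\rangle\,|D(w-q)|\ \ge\ 0.
$$
Hence $\int_Bf\ge\int_D\sigma_k(D^2q)\ge(m/r^2)^k|B_{r/4}|$, which is the
required bound on $m$.
\end{Proof}

\section{Phases and indices} \label{index}

The graph of a symmetric matrix $X$, with eigenvalues
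$\lambda_1\le\ldots\le\lambda_n$, is a Lagrangian plane in $\C^n$ of phase
$\Theta=\sum\arctan\lambda_i$. If $X$ is invertible, this plane meets $\R^n$
at angles $\alpha_i\in(0,\pi)$, congruent to $\arctan\lambda_i$ modulo $\pi$.
The Floer index used in \cite[Section 3.2]{TY} is then
$$
\frac1\pi\Big(\sum\alpha_i-\Theta\Big)=\ind X,
$$
where $\ind X$ is the number of negative eigenvalues. So for planes in nearly
the same position, a change of index shows up as a change of phase. We want a
statement of this kind for Hessian equations.

\subsection{The phase of a cone}

Let $\Gamma$ be either $\Gamma_k$ or the cone
$P_k=\{\lambda_1+\ldots+\lambda_k>0\}$, which is also open, convex and
$O(n)$-invariant. In place of $\Theta$ we use the \emph{phase}
\begin{equation} \label{phase}
\theta(X)=\sup\{t\in\R:\ X-tI\in\overline\Gamma\}.
\end{equation}
It is continuous, concave, $O(n)$-invariant and nondecreasing in $X$, and
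$\theta(X+tI)=\theta(X)+t$. We have $\Gamma=\{\theta>0\}$ and
$\overline\Gamma=\{\theta\ge0\}$.

For continuous $v$, inequalities on $\theta(D^2v)$ are meant in the viscosity
sense. Thus lower bounds are tested by $C^2$ functions touching from above, and
upper bounds by those touching from below. For $\Gamma=\Gamma_k$, the maximal
functions are those with $\theta(D^2v)=0$; their gradient graphs play the part
of special Lagrangians. For $\Gamma=P_k$, the operator
$k\theta=\lambda_1+\ldots+\lambda_k$ is the truncated Laplacian. Put
$$
c=\frac1{n-k+1}\ \ \text{for }\Gamma_k,\qquad c=\frac1k\ \ \text{for }P_k.
$$

\begin{Lemma} \label{edge}
Let $e$ be a unit vector with $Me=0$, and let $K>0$. If
$\theta(M-Ke\otimes e)\ge0$, then $\theta(M)\ge cK$.
\end{Lemma}

\begin{Proof}
Write the eigenvalues of $M$, unordered, as $(0,\lambda')$ with
$\lambda'\in\R^{n-1}$. Identifying vectors with diagonal matrices, we are given
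that $(-K,\lambda')\in\overline\Gamma$.

Take $\Gamma=\Gamma_k$ first. For $0<\delta<cK$ consider the path
$$
\ell(t)=(t-K,\lambda')+(\delta-ct)(1,\ldots,1),\qquad t\in[0,K].
$$
It starts in $\Gamma_k$. Its first coordinate $\ell_1$ is negative at both
ends, and so throughout. Let $\ell'$ denote the other coordinates. We use the
identities $\sum_i\partial_i\sigma_k=(n-k+1)\sigma_{k-1}$ and
$\sigma_{k-1}(\ell)=\sigma_{k-1}(\ell')+\ell_1\sigma_{k-2}(\ell')$, where
$\sigma_0=1$ and $\sigma_{-1}=0$. They give
$$
\frac d{dt}\,\sigma_k(\ell)=\sigma_{k-1}(\ell')-\sigma_{k-1}(\ell)
=-\ell_1\,\sigma_{k-2}(\ell').
$$
While $\ell\in\Gamma_k$ this is nonnegative, because
$\sigma_{k-2}(\ell')=\partial_1\sigma_{k-1}(\ell)\ge0$ there. As $\sigma_k$
vanishes on $\partial\Gamma_k$, the path never leaves $\Gamma_k$. At $t=K$ this
says $\theta(M)>cK-\delta$. Now let $\delta\to0$.

For $\Gamma=P_k$ the hypothesis forces $k\ge2$, and says that any $k-1$ entries
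of $\lambda'$ have sum at least $K$. Averaging, any $k$ entries have sum at
least $kK/(k-1)$. So any $k$ entries of $(0,\lambda')$ have sum at least $K$.
\end{Proof}

\subsection{A jump in the index}

The following configuration is the one that will arise at our intersection
point. The matrix $M$ in the proof is a place where an increasing path from $X$
to $Y$ fails to be transverse to $\R^n$, so that the index drops. Lemma
\ref{edge} measures the phase gained in getting there.

\begin{Lemma} \label{jump}
Let $e$ be a unit vector and $K>0$. Suppose that
\begin{equation} \label{pair}
X(\zeta+te)-Y(\zeta)\le-Kt^2\qquad\text{for all }\zeta\in\R^n,\ t\in\R.
\end{equation}
Then $\ind Y\le\ind X-1$. If also $\theta(X)\ge0$, then $\theta(Y)\ge cK$.
\end{Lemma}

\begin{Proof}
Taking $\zeta=0$ gives $X(e)\le-K$. So we may define
$$
M(\zeta)=\max_tX(\zeta+te),\quad\text{that is,}\quad
M=X+w\otimes w,\quad w=\frac{Xe}{\sqrt{-X(e)}}.
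$$
Then $Me=0$, and $M\le Y$ by (\ref{pair}). Completing the square in the
$e$-direction shows that $\ind X=\ind M+1\ge\ind Y+1$.

Write $w=ae+w'$ with $w'\perp e$, so that $a^2=-X(e)\ge K$. The reflection $S$
in $e^\perp$ preserves $M$. Therefore
$$
\tfrac12(X+SXS)=M-a^2e\otimes e-w'\otimes w'\ \le\ M-Ke\otimes e.
$$
If $\theta(X)\ge0$, the left hand side has nonnegative phase, by invariance and
concavity. So the right hand side does too, and Lemma \ref{edge} gives
$\theta(Y)\ge\theta(M)\ge cK$.
\end{Proof}

\section{Lipschitz constants} \label{stab}

Suppose for a moment that $v$ is smooth, and let $\Lambda$ be the graph of
$Dv$. Given a strictly concave increasing $\varphi$, consider the action
$$
v(x)-v(y)-\varphi(|x-y|).
$$
At a critical point with $x\ne y$ we have $Dv(x)=Dv(y)=p$, where $p$ is
parallel to $x-y$ and $|p|=\varphi'(|x-y|)$. So critical points are
intersections of $\Lambda$ with its image under a hamiltonian flow whose
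hamiltonian depends only on $|p|$. At a maximum, $D^2v(x)$ and $D^2v(y)$ satisfy
(\ref{pair}) with $K=-\varphi''$. By Lemma \ref{jump} their phases cannot both
be zero, so there is no such intersection.

To localise this, and to allow $v$ to be merely continuous, we use the theorem
on sums \cite[Theorem 3.2]{CIL}. Suppose $v_1,v_2$ are continuous,
$v_1(x)-v_2(y)-\Phi(x,y)$ has a local maximum, and $\Phi$ is $C^2$ near that
point with Hessian $H$ there. The theorem says that for every $\eta>0$ there
are matrices $X,Y$ with
\begin{equation} \label{sums}
\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le H+\eta H^2,
\end{equation}
where $X$ is a limit of Hessians of functions touching $v_1$ from above, and
$Y$ is a limit of Hessians of functions touching $v_2$ from below.

\begin{Theorem} \label{lip}
Let $v\in C(\overline B_r)$ satisfy $0\le\theta(D^2v)\le\beta$ in $B_r$.
Suppose that, for some $L,\varepsilon\ge0$,
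$$
v(x)-v(y)\le L|x-y|+\varepsilon\qquad\text{for all }x,y\in\overline B_r.
$$
Then
$$
\Lip(v;\overline B_{r/2})\ \le\
L+\frac1c\left(\frac{8\varepsilon}r+\frac{\beta r}4\right).
$$
\end{Theorem}

\begin{Proof}
Set $\kappa=32\varepsilon/r^2$, and take any $K>(\kappa+\beta)/c$. As $c\le1$,
we have $K>\kappa$. Fix $z\in\overline B_{r/2}$, and define
$$
\varphi(s)=Ls+\frac K2\,s\Big(\frac r2-s\Big),\qquad
\Psi(x,y)=v(x)-v(y)-\varphi(|x-y|)-\frac\kappa2|y-z|^2,
$$
on the compact set where $|y-z|\le r/4$ and $s:=|x-y|\le r/4$. We claim that
$\Psi\le0$.

By hypothesis,
$$
\Psi\le\varepsilon-\frac K2\,s\Big(\frac r2-s\Big)-\frac\kappa2|y-z|^2.
$$
So $\Psi\le0$ when $|y-z|=r/4$ or $s=r/4$. It is also clear that $\Psi\le0$
when $s=0$. A positive maximum would therefore be attained at an interior point
with $x\ne y$.

There we apply (\ref{sums}) to $v_1=v$, $v_2=v+\frac\kappa2|\cdot-z|^2$ and
$\Phi=\varphi(|x-y|)$. Since $\theta$ is continuous, the resulting matrices
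satisfy
\begin{equation} \label{phases}
\theta(X)\ge0,\qquad\theta(Y)\le\kappa+\beta.
\end{equation}
Let $Z$ be the Hessian of $\varphi(|\cdot|)$ at $x-y$. Then
$$
H=\begin{pmatrix}Z&-Z\\-Z&Z\end{pmatrix},\qquad
H^2=2\begin{pmatrix}Z^2&-Z^2\\-Z^2&Z^2\end{pmatrix},
$$
and $e=(x-y)/s$ is an eigenvector of $Z$ with eigenvalue $\varphi''=-K$.
Evaluating (\ref{sums}) on the vector $(\zeta+te,\zeta)$ gives (\ref{pair}),
with $K$ replaced by $K'=K-2\eta K^2$. For small $\eta$ we still have
$cK'>\kappa+\beta$. So Lemma \ref{jump} contradicts (\ref{phases}), and the
claim is proved.

Putting $y=z$ we get $v(x)-v(z)\le(L+Kr/4)|x-z|$ whenever $|x-z|\le r/4$. Since
$z$ was any point of the convex set $\overline B_{r/2}$, it follows that
$\Lip(v;\overline B_{r/2})\le L+Kr/4$. Finally let $K$ decrease to
$(\kappa+\beta)/c$.
\end{Proof}

For $\Gamma_k$ and $L=\beta=0$ this is the known gradient estimate of \cite{Tr}.
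For our main result the point is the coefficient of $L$. For $P_k$, the case
$L=0$ is already of interest. Lipschitz estimates for these operators are
proved for $k=1$ in \cite{BGI}, and for sums involving both $\lambda_1$ and
$\lambda_n$ in \cite{Vi}. We obtain an interior estimate for every $k$.

\begin{Corollary}
If $u\in C(\overline B_R)$ satisfies
$-F\le(\lambda_1+\ldots+\lambda_k)(D^2u)\le F$ in the viscosity sense, for a
constant $F$, then
$\Lip(u;\overline B_{R/2})\le8kR^{-1}\osc_{B_R}u+5FR$.
\end{Corollary}

\begin{Proof}
Centre the ball at the origin. Apply Theorem \ref{lip} for $P_k$ to
$v=u+F|x|^2/2k$, with $L=0$, $\beta=2F/k$ and $\varepsilon=\osc u+FR^2/2k$.
\end{Proof}

From now on $\Gamma=\Gamma_k$. We will also need the following usual
consequence of a gradient estimate.

\begin{Lemma} \label{sup}
If $h\in C(\overline B_r)$ is maximal in $B_r$, then
$\sup_{B_{r/2}}|h|\le Cr^{-n}\int_{B_r}|h|$.
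\end{Lemma}

\begin{Proof}
Let $d$ be the distance to $\partial B_r$. We may assume that $d^n|h|$ has a
positive maximum, at $p$ say. Put $\rho=d(p)/2$. On $\overline B_\rho(p)$ we
have $|h|\le2^n|h(p)|$, so Theorem \ref{lip} with $L=\beta=0$ gives
$\Lip(h;B_{\rho/2}(p))\le C|h(p)|/\rho$. Thus $|h|\ge|h(p)|/2$ on a ball about
$p$ of radius $\rho/C$. Integrating over that ball gives
$d(p)^n|h(p)|\le C\int_{B_r}|h|$. As $d\ge r/2$ on $B_{r/2}$, the lemma follows.
\end{Proof}

\section{An example: a sum over scales} \label{eg}

Before proving (\ref{goal}) we show that it is the best one can expect. For a
smooth radial function, $E(0,r)$ is a constant multiple of $|Du|$ on
$\partial B_r$, so one might hope that a bound on $\sup_rE$ would be enough.
One might also hope for a bound on $|Du|^k$ by the linear potential
$\int E^k\,dr/r$, as its analogue holds for the $p$-Laplacian \cite{KuM2}. For
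$1<k<n$ both hopes fail, because the gradients produced at different scales can
add up.

\begin{Theorem} \label{ex}
For $1\le k<n$ there is a continuous $k$-convex $u$ on $B_1$, with $u(0)=0$ and
$u(te_1)/t\to\infty$ as $t\downarrow0$, such that $\mu_k[u]=f\,dx$ with
$$
f(x)\le C\big(|x|\log(2/|x|)\big)^{-k}.
$$
In particular $\int_0^1E(0,r)^q\,dr/r<\infty$ for every $q>1$, and
$f\in L^{n/k,s}(B_1)$ for every $s>1/k$.
\end{Theorem}

\begin{Proof}
Let $\gamma=n/k>1$, and consider the smooth function
$$
U(x)=\int_0^{|x|}\tau(1+\tau^2)^{-\gamma/2}\,d\tau.
$$
The eigenvalues of $D^2U$ are $(1+|x|^2)^{-\gamma/2}(b,1,\ldots,1)$, where
$b=1-\gamma|x|^2/(1+|x|^2)$ exceeds $1-n/k$. Since
$\sigma_l(b,1,\ldots,1)=\binom{n-1}{l-1}(b-1+n/l)$ is then positive for
$l\le k$, the function $U$ is $k$-convex. Also
$|D^2U|\le C(1+|x|)^{-\gamma}$, and $0\le U\le C(1+|x|)^{1-\delta}$ for some
$\delta>0$. So
$$
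u(x)=\sum_{j\ge1}\frac{2^{-j}}j\,\big(U(e_1+2^jx)-U(e_1)\big)
$$
converges uniformly on $B_1$ to a $k$-convex function with $u(0)=0$.

For $2^{-m}<|x|\le2^{1-m}$, the Hessian of any partial sum is at most
$$
C\sum_{j\le m}\frac{2^j}j+C\sum_{j>m}\frac{2^j}j\,2^{-\gamma(j-m)}
\ \le\ C\,\frac{2^m}m.
$$
This gives the stated bound on $f$ for the partial sums. The bound is
integrable as $k<n$, so it passes to $u$ by (a). It implies
$E(0,r)\le C/\log(2/r)$. It also implies that the decreasing rearrangement of
$f$ satisfies $t^{k/n}f^*(t)\le C\log(1/t)^{-k}$ for small $t$. The last two
assertions follow.

Finally, at $x=te_1$ with $t>0$ every term of the series is positive, and the
$j$th is at least $t/(Cj)$ if $2^jt\le1$. As $\sum1/j$ diverges,
$u(te_1)/t\to\infty$.
\end{Proof}

\section{The estimate} \label{est}

A $k$-convex function may take the value $-\infty$ on a dense set, so the
natural pointwise statement is one-sided. For $u$ integrable on $B_R(x)$, put
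$$
A(x,R)=R^{-n-1}\inf_{a\in\R}\int_{B_R(x)}|u-a|.
$$

\begin{Theorem} \label{main}
Let $1\le k\le n$, let $u$ be $k$-convex and integrable on $B_R(x)$, and define
$E$ by (\ref{E}) with $\mu=\mu_k[u]$. If $0<\rho=|y-x|\le R/32$, then
\begin{equation} \label{two}
u(y)\ \le\ u(x)+C\rho\left(A(x,R)+
\int_0^R\min\Big(1,\frac r\rho\Big)E(x,r)\,\frac{dr}r\right)
\end{equation}
whenever the integral is finite, and in that case $u(x)>-\infty$.

Consequently, if $u$ is $k$-convex on a domain $\Omega$, then for almost every
$x\in\Omega$ and every ball $B_R(x)\Subset\Omega$,
$$
|Du(x)|\ \le\ C\int_0^RE(x,r)\,\frac{dr}r+CA(x,R).
$$
\end{Theorem}

For $\rho$ comparable to $R$, (\ref{two}) is Labutin's upper estimate for $-u$.
The new content is in the limit $\rho\to0$.

\subsection*{Proof of the estimate}

We replace $u$ by maximal functions on a sequence of shrinking balls. First we
show that consecutive ones are uniformly close, then that their Lipschitz
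constants grow only by the sum of the errors. Smoothness is assumed for these
two steps and removed at the end.

So suppose for now that $u$ is smooth and $k$-convex near
$\overline B_{R/2}(x)$. All balls will be centred at $x$. For $j\ge0$ set
$$
r_j=4^{-j-1}R,\qquad B^j=B_{r_j},\qquad v_j=u^{B^j},\qquad
E_j=\left(\frac{\mu(\overline{B^j})}{r_j^{\,n-k}}\right)^{1/k},
$$
and let $A_0=R^{-n-1}\int_{B_{R/2}}|u-a|$ for some fixed $a\in\R$.

\begin{Lemma} \label{close}
On $\overline B_{r_j/8}$ we have $0\le v_j-v_{j+1}\le Cr_jE_j$.
\end{Lemma}

\begin{Proof}
On $\partial B^{j+1}$ we have $v_{j+1}=u\le v_j$. Since $v_j$ is maximal in
$B^{j+1}$, (c) gives $v_{j+1}\le v_j$ there.

Let $w$ be given by Lemma \ref{mass} for the ball $B^j$, and put
$h=w^{B^{j+1}}$, so that $w\le h\le0$ on $B^{j+1}$. The function $v_j+h$ is
$k$-convex in $B^{j+1}$, and on the boundary it equals $v_j+w\le u$. So
$v_j+h\le v_{j+1}$, by (c) again. Now $B^{j+1}=B_{r_j/4}$, and Lemmas \ref{sup}
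and \ref{mass} give
$$
\sup_{B_{r_j/8}}|h|\ \le\ Cr_j^{-n}\int_{B_{r_j/4}}|w|\ \le\
Cr_j^{2-n/k}\big(\mu(B^j)+\delta|B^j|\big)^{1/k}.
$$
This bounds $v_j-v_{j+1}$, which does not depend on $\delta$. Letting
$\delta\to0$ gives the lemma.
\end{Proof}

\begin{Lemma} \label{grow}
The constants $L_j=\Lip(v_j;\overline B_{r_j/8})$ satisfy
$L_j\le CA_0+C\sum_{i<j}E_i$.
\end{Lemma}

\begin{Proof}
By the mean value inequality, $u-a\le CRA_0$ on $\overline{B^0}$. As $v_0$ is
subharmonic, it follows that $u-a\le v_0-a\le CRA_0$ on $B^0$. Lemma \ref{sup}
then gives $|v_0-a|\le CRA_0$ on $\overline B_{r_0/2}$. So Theorem \ref{lip},
with $L=\beta=0$, gives $L_0\le CA_0$.

Next, by Lemma \ref{close}, for $p,p'\in\overline B_{r_j/8}$,
$$
v_{j+1}(p)-v_{j+1}(p')\ \le\ L_j|p-p'|+Cr_jE_j.
$$
Apply Theorem \ref{lip} to $v_{j+1}$ on this ball, with $L=L_j$ and $\beta=0$.
It gives $\Lip(v_{j+1};\overline B_{r_j/16})\le L_j+CE_j$. Since
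$r_{j+1}/8=r_j/32$, we conclude that
$$
L_{j+1}\ \le\ L_j+CE_j,
$$
and the lemma follows by induction.
\end{Proof}

Given $y$, choose $j\ge0$ with $r_j/32<\rho\le r_j/8$, and let $N>j$. Then
$$
u(y)\le v_j(y)\le v_j(x)+L_j\rho,\qquad
v_j(x)\le v_N(x)+C\sum_{i=j}^{N-1}r_iE_i,
$$
the last by Lemma \ref{close}. Also $v_N(x)\le\max_{\overline{B^N}}u$. So
\begin{equation} \label{finite}
u(y)\ \le\ \max_{\overline{B^N}}u+C\rho\Big(A_0+\sum_{i<j}E_i\Big)
+C\sum_{i=j}^{N-1}r_iE_i.
\end{equation}

Now let $u$ be as in the theorem, and apply (\ref{finite}) to its
mollifications $u_\tau$ by a radial kernel supported in $B_\tau$. As $u$ is
subharmonic, $u\le u_\tau$. For small $\tau$ we have
$\max_{\overline{B^N}}u_\tau\le\sup_{B_{2r_N}}u$. Moreover $u_\tau\to u$ in
$L^1_{\rm loc}$, so by (a),
$$
\limsup_{\tau\to0}\ \mu_k[u_\tau](\overline{B^i})\ \le\ \mu(\overline{B^i}).
$$
Only finitely many $i$ occur in (\ref{finite}). It therefore holds for $u$
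itself, with $\sup_{B_{2r_N}}u$ as the first term on the right. Letting
$N\to\infty$, this term tends to $u(x)$ by upper semicontinuity. Taking the
infimum over $a$ replaces $A_0$ by $A(x,R)$.

It remains to compare the sums with the integral. The intervals $(r_i,2r_i)$
are disjoint and lie in $(0,R)$, and on the $i$th we have $E_i\le CE(x,r)$. For
$i<j$ we have $r_i>\rho$, so $\min(1,r/\rho)=1$ on that interval. For $i\ge j$
we have $r_i<32\rho$, so $r_i\le32\rho\min(1,r/\rho)$ on it. This proves
(\ref{two}).

Finiteness of the integral does not depend on $\rho$. So if it were finite and
$u(x)=-\infty$, then $u$ would be $-\infty$ on a whole ball, which is
impossible for a subharmonic function.

Lastly, subharmonic functions lie in $W^{1,1}_{\rm loc}$. So at almost every
$x$, the function $u$ is approximately differentiable, with approximate
gradient $Du(x)$. At such a point an inequality $u(y)\le u(x)+G|y-x|$ for all
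$y$ near $x$ implies $|Du(x)|\le G$. Using $\min(1,r/\rho)\le1$ in (\ref{two})
gives the gradient bound, and completes the proof of Theorem \ref{main}.
\hfill$\square$

\subsection*{Consequences}

Recall that for $p>1$ and $s>0$, the Lorentz space $L^{p,s}$ consists of the
functions $f$ with $\int_0^\infty(t^{1/p}f^{**}(t))^s\,dt/t<\infty$, where
$f^{**}(t)=t^{-1}\int_0^tf^*$.

\begin{Corollary} \label{cor}
Let $1\le k<n$, and let $u$ be $k$-convex on $\Omega$ with $\mu_k[u]=f\,dx$.
\begin{itemize}
\item[(i)] If $f\in L^{n/k,1/k}_{\rm loc}$, and in particular if
$f\in L^q_{\rm loc}$ for some $q>n/k$, then $u$ is locally Lipschitz. This is
false for $L^{n/k,s}_{\rm loc}$ with any $s>1/k$.
\item[(ii)] If $f\in L^q_{\rm loc}$ with $1<q<n/k$, then
$Du\in L^{nkq/(n-kq)}_{\rm loc}$.
\end{itemize}
\end{Corollary}

\begin{Proof}
Fix a compact subset of $\Omega$, and a radius $R$ such that its closed
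$R$-neighbourhood lies in $\Omega$. Replace $f$ by zero outside that
neighbourhood. For $x$ in the compact set, $A(x,R)$ is bounded. Write
$W(x)=\int_0^RE(x,r)\,dr/r$.

For (i), we have $\mu(B_r(x))\le|B_r|\,f^{**}(|B_r|)$. Substituting $t=|B_r|$
gives
$$
W(x)\le C\int_0^\infty\big(t^{k/n}f^{**}(t)\big)^{1/k}\,\frac{dt}t<\infty,
$$
uniformly in $x$. Now apply (\ref{two}) at both $x$ and $y$. The counterexample
for $s>1/k$ is Theorem \ref{ex}.

For (ii) we use Hedberg's splitting. Let $\mathcal Mf$ be the
Hardy--Littlewood maximal function. We have both
$E(x,r)\le Cr\,\mathcal Mf(x)^{1/k}$ and
$E(x,r)\le C_q\,r^{1-n/(kq)}\|f\|_q^{1/k}$. Use the first for
$r<(\|f\|_q/\mathcal Mf(x))^{q/n}$ and the second for larger $r$. This gives
$$
W\le C_q\,\|f\|_q^{q/n}\,(\mathcal Mf)^{1/k-q/n}.
$$
As $\mathcal Mf\in L^q$, the result follows from Theorem \ref{main}.
\end{Proof}

Two limitations should be pointed out. For quasilinear equations, uniform decay
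of the potential also makes the gradient continuous. For $k\ge2$ no condition
on the smallness of $\mu$ can do this, as $|x_1|$ shows, so Lipschitz
continuity is the end of the scale. And our argument uses the convexity of
$\Gamma$ in an essential way, both in Lemma \ref{jump} and in adding $v_j$ to
$h$. Some such hypothesis is needed: for the special Lagrangian equation of
subcritical phase, whose level set is not convex, even the interior gradient
estimate fails \cite{FLW}.

\end{document}
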